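\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem*{fin}{Finiteness Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\be}{\mathbf{e}}

\begin{document}

\title{Blow-up rates of degenerate neckpinches in Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Angenent, Isenberg, and Knopf constructed, for each integer $k\geq3$, rotationally symmetric Ricci flows whose curvature blows up like $(T-t)^{-2+2/k}$. We prove that these are the only Type-II rates on closed three-manifolds, with no symmetry assumption, and on rotationally symmetric spheres of any dimension. The same analysis shows that a three-dimensional Ricci flow through singularities has finitely many singular times in every bounded time interval.
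\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Gu and Zhu \cite{GZ08} proved that Ricci flow on a sphere can form a Type-II singularity. Following the formal analysis in \cite{AIK11}, Angenent, Isenberg, and Knopf \cite{AIK15} constructed, for all integers $n\geq2$ and $k\geq3$, rotationally symmetric solutions on $\cS^{n+1}$ that form a degenerate neckpinch with
\begin{equation}\label{rate}
\sup|\Rm(\cdot,t)|\sim\frac{C}{(T-t)^{2-2/k}}.
\end{equation}
They asked whether compact solutions can blow up at other rates. We show here that in dimension three every Type-II singularity obeys \eqref{rate} for some integer $k\geq3$. The same is true of rotationally symmetric spheres in all dimensions.

Some restriction is needed. Wu \cite{Wu14} found noncompact rotationally symmetric solutions with rate $(T-t)^{-\lambda}$ for every $\lambda\geq2$, and Stolarski \cite{Sto19} found arbitrarily fast polynomial rates on closed manifolds of high dimension. In dimension three, the work of Perelman \cite{Per02} and Brendle \cite{Bre20} identifies the blow-up limits, but not the scales at which they appear. Fang and Li \cite{FL25} proved strong uniqueness of cylindrical tangent flows. Bamler and Lai \cite{BL26} approximate flows near a cylinder by finite-dimensional systems, to any finite order. For symmetric Type-I neckpinches, Mahmoudian \cite{Mah23} showed that the profiles of \cite{AK07,AIK15} are the only possible ones. We know of no earlier upper bound for the Type-II rate of a general three-dimensional solution.

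\medskip

We consider maximal solutions $g(t)$, $0\leq t<T<\infty$, on closed connected manifolds $M^{n+1}$, $n\geq2$, with the following property.
\begin{itemize}
\item[(H)] Every sequence of points and times with $|\Rm|\to\infty$ has a subsequence along which the parabolically rescaled flows converge smoothly, for nonpositive times, to a \emph{model}. The models are the noncompact quotients of the shrinking cylinder $\cS^n\times\R$, the Bryant soliton, and the compact ancient solutions with positive curvature operator.
\end{itemize}
Every closed three-dimensional solution satisfies (H), by \cite{Per02,Bre20}. So does every ${\rm SO}(n+1)$-invariant solution on $\cS^{n+1}$; see \cite{GZ08,LZ22} and \cite[\S3]{BHZ22}. Let $\gamma$ be the round metric on $\cS^n$ with $\Ric=\gamma/2$.

\begin{main}
Let $g(t)$ be a Ricci flow on a closed three-manifold, or an ${\rm SO}(n+1)$-invariant Ricci flow on $\cS^{n+1}$, or any closed solution satisfying {\rm(H)}. Suppose that it becomes singular at $T<\infty$. Then either the singularity is Type-I, or there exist an integer $k\geq3$ and a real number $b\neq0$ such that
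\[
\max R(\cdot,t)\sim\frac{k^{-2}|b|^{-2/k}}{(T-t)^{2-2/k}}\qquad(t\nearrow T).
\]
In the second case, $\sup|\Rm|\sim c_n\max R$, and the rescalings at the maxima of $R$ converge to the Bryant soliton. Moreover, there is a point of $M$ near which the metric, pulled back by suitable time-dependent local diffeomorphisms, has the form
\[
(1+o(1))\big(dx^2+(T-t+bx^k)\,\gamma\big),\qquad|x|\leq c\,(T-t)^{1/k}.
\]
\end{main}

Every $k\geq3$ occurs by \cite{AIK15}, so the list of rates is exact. In particular, all these solutions satisfy $\sup|\Rm|=o((T-t)^{-2})$, and no smaller exponent works for all of them.

The proof is local, and it also applies to the singular Ricci flows of Kleiner and Lott \cite{KL17}, which continue three-dimensional solutions through their singularities. Call $T$ a \emph{singular time} of such a flow if $R\to\infty$ along a sequence of points whose times tend to $T$. It was shown in \cite{KL18} that the times with noncompact time slice form a set of Minkowski dimension at most $1/2$. For mean curvature flow, finiteness of the singularities is known for generic initial surfaces \cite{DHS26}. No genericity is needed in the following result.

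\begin{fin}
A three-dimensional singular Ricci flow has finitely many singular times in every bounded interval. Consequently, the Main Theorem describes the approach to each of them.
\end{fin}

The main difficulty is to control necks that are flat to infinite order. We do this by extending the metric holomorphically in the axial variable. Several of the tools are borrowed. The extension uses Angenent's parameter trick \cite{Ang90}, localized as in \cite{EPS03}, on domains like those known from the control theory of the heat equation \cite{DE18}. Lemma~\ref{backward} is a form of the neck stability theorem of \cite{KL17}. The conformal gauge modes that we damp in Section~\ref{coords} are handled in another way in \cite{BL26}. Classification by order of vanishing goes back to Herrero and Vel\'azquez \cite{HV93} for the semilinear heat equation.

Sections~\ref{models} and \ref{coords} set up the geometry and the coordinates, and Section~\ref{outline} outlines the argument. Sections~\ref{charts}--\ref{interface} contain the analysis, and Section~\ref{proofs} deduces the two theorems.

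\section{Singularity models and worldlines}\label{models}

We work in two settings at once. In the \emph{closed setting}, $g(t)$ is a closed solution on $[0,T)$ satisfying (H), and a worldline is a point of $M$. In the \emph{singular setting}, $\cM$ is a singular Ricci flow, considered on a bounded time interval, and a worldline is an integral curve of the time vector field. Such a flow is smooth near $t=0$, and we use two further facts about it; see \cite[\S5]{KL17}, \cite[\S5]{BK22}, and \cite{Bre20}. First, $R$ is bounded below and proper on $\cM_{\leq S}$ for each $S<\infty$. Thus a worldline can be continued as long as $R$ stays bounded on it and $t>0$. Second, the conclusion of (H) holds for sequences in $\cM_{\leq S}$. Constants below may depend on the flow.

By (H), we have $|\Rm|\leq CR$ and $|\pl_tR^{-1}|\leq C$ wherever $|\Rm|$ is large. So we may move a base point forward along its worldline by a time $c/R$, apply (H) again, and repeat. This shows that convergence to a model persists on every compact interval in the lifespan of the model (in the closed setting, for times before $T$).

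Define
\[
\Theta:=\frac{n}{2R},\qquad\omega:=\frac{\text{least eigenvalue of }\Ric}{R}.
\]
On the cylindrical models, $\omega=0$ and $\pl_t\Theta=-1$. On the other models $\omega>0$, and $\omega\to1/(n+1)$ along each worldline at the end of the lifespan. Indeed, worldlines of the Bryant soliton approach its tip, and the compact models become round \cite{Ham82,BW08}. On the Bryant soliton, $\omega\to0$ at spatial infinity.

A \emph{neck sequence} is a sequence $(q_i,t_i)$ with $R\to\infty$ and $\omega\to0$. All its limit models are cylindrical. We associate to it the times
\[
T_i:=t_i+\Theta(q_i,t_i).
\]
We say that $(q,t)$ is \emph{$\delta$-necklike for $T'$} if $0<T'-t\leq\delta$ and, at $(q,t)$,
\[
|\omega|\leq\delta,\qquad|\Theta-(T'-t)|\leq\delta\,(T'-t).
\]
By (H), if $\delta$ is small, the rescaled flow near such a point is as close as we wish to a quotient of the cylinder $dx^2+(T'-t)\gamma$. A worldline is \emph{cylindrical with singular time $T$} if, for every $\delta$, it is $\delta$-necklike for $T$ at all times $t<T$ close to $T$.

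\begin{lemma}\label{backward}
For each $\delta>0$ there is $d(\delta)>0$ with the following property. For every neck sequence and all large $i$, the worldline $q_i$ is $\delta$-necklike for $T_i$ throughout $[T_i-d(\delta),t_i]$. If $t_i\to T$, a subsequence of these worldlines converges to a cylindrical worldline with singular time $T$.
\end{lemma}

\begin{proof}
Fix $0<\delta_1<1/(n+1)$. We claim there is $R_1$ such that, if $R\geq R_1$ along a worldline on $[t',t]$ and $|\omega|\leq1/R_1$ at time $t$, then $|\omega|<\delta_1$ on $[t',t]$. If not, take a sequence of counterexamples and rescale at the last times at which $|\omega|=\delta_1$. The limit model is not cylindrical. Along its base worldline, $\omega$ stays positive and eventually exceeds $\delta_1$. But along the approximating worldlines, $|\omega|$ stays below $\delta_1$ until it reaches values tending to zero. This is a contradiction.

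If $\delta_1$ is small and $R_1$ is large, (H) gives $|\pl_t\Theta+1|\leq\delta$ along such a worldline. Integrating backward from $t_i$, we get $|\Theta-(T_i-t)|\leq\delta(T_i-t)$. This keeps $R\geq R_1$ as long as $T_i-t$ is at most a constant $d(\delta)$. The last assertion follows from compactness of $M$, or from properness of $R$.
\end{proof}

In the closed setting, let $Z\subset M$ be the set of cylindrical worldlines with singular time $T$. Lemma~\ref{backward}, applied to constant sequences, shows that every point of $Z$ is $\delta$-necklike for $T$ on $(T-d(\delta),T)$. Hence $Z$ is compact.

\section{Coordinates for the neck region}\label{coords}

\subsection{The gauge}
For a metric $g$ on $\cS^n\times I$, where $I\subset\R$ is an interval, let $A(x)$ and $F(x)$ be the $\gamma$-averages over $\cS^n\times\{x\}$ of $g(\pl_x,\pl_x)$ and $\frac1n\tr_\gamma g$. Let $\bar\Gamma$ be the product connection, and let $\Pi$ be the projection onto the first spherical harmonics of each cross-section. Put
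\[
V[g]:=g^{ij}(\Gamma_{ij}^l-\bar\Gamma_{ij}^l)\,\pl_l+F^{-2}\,\nabla^\gamma(\Pi\tr_\gamma g).
\]
This is DeTurck's vector field plus a term of lower order. A \emph{chart} is a local diffeomorphism from $\cS^n\times I$ into a time slice. It need not be injective, so quotient necks need no separate treatment. We evolve charts so that the pulled-back metric solves
\begin{equation}\label{gauged}
\pl_tg=-2\Ric(g)+\mathcal{L}_{V[g]}\,g.
\end{equation}
This equation is local in $x$. It is invariant under parabolic scaling, affine changes of $x$, and ${\rm O}(n+1)$.

\subsection{The equation on a cross-section}
Given constants $T'$ and $\beta>0$, set $\tau=-\log(T'-t)$ and $d\sigma=\beta e^{\tau/2}dx$, and write
\[
e^\tau g=(1+h_0)\,d\sigma^2+2h_1\,d\sigma+\gamma+h_2.
\]
For each $(x,\tau)$, the triple $h=(h_0,h_1,h_2)$ consists of a function, a one-form, and a symmetric two-tensor on $\cS^n$. The rotation-invariant triples are spanned by $\be_0=(1,0,0)$ and $\be_2=(0,0,\gamma)$. We write
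\[
h=a\,\be_0+u\,\be_2+w,
\]
where $w=h^\perp$ is $L^2$-orthogonal to $\be_0$ and $\be_2$. Thus
\[
A=\beta^2(1+a),\qquad\theta:=F-(T'-t)=e^{-\tau}u.
\]
With $D:=\beta^{-1}e^{-\tau/2}\pl_x$, equation \eqref{gauged} takes the form
\begin{equation}\label{heq}
\pl_\tau h=\cA h+\cN[h],\qquad\cN[h]=\cN(h,Dh,D^2h).
\end{equation}
Here $\cA$ is the linearization at $h=0$ on $x$-independent tensors, and $\cN$ is a fixed nonlinear operator on $\cS^n$.

The linearized Ricci--DeTurck operator is the Lichnerowicz Laplacian, and the rescaling cancels its Ricci terms. A first harmonic $Y$ satisfies $\mathcal L_{\nabla Y}\gamma=-Y\gamma/(n-1)$. It follows that $\cA$ acts as
\begin{itemize}
\item $\Delta_\gamma$ on $h_0$, and the rough Laplacian on $h_1$;
\item the rough Laplacian minus $\frac1{n-1}$ on the trace-free part of $h_2$;
\item $\Delta_\gamma+1-\frac n{n-1}\Pi$ on the trace of $h_2$.
\end{itemize}
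The first two positive eigenvalues of $-\Delta_\gamma$ are $\frac n{2(n-1)}$ and $\frac{n+1}{n-1}$. Hence $\cA\be_2=\be_2$, $\cA\be_0=0$, and $\cA$ is negative definite on the orthogonal complement.

From now on all tensors are complexified. Fix $\alpha\in(0,1)$. Choose $\nu>0$ and a norm $\|\cdot\|$ equivalent to that of $C^{2+\alpha}(\cS^n)$ such that $\|e^{\cA}w\|\leq e^{-2\nu}\|w\|$ on the complement. Let $X$ and $Y$ be the parabolic H\"older spaces $C^{2+\alpha,1+\alpha/2}$ and $C^{\alpha,\alpha/2}$ on $\cS^n$ times a unit $\tau$-interval.

The map $\cN:X^3\to Y$ is holomorphic near the origin, and its derivative in the first variable vanishes there. So for arguments of norm at most a small $\ve_1$,
\begin{equation}\label{lip}
\|\cN(h,p,q)-\cN(h',p',q')\|_Y\leq C\big(\ve_1\|h-h'\|_X+\|p-p'\|_X+\|q-q'\|_X\big).
\end{equation}
If $h,p,q$ are invariant, so is $\cN(h,p,q)$. If $h$ is invariant, then $\cN(h,0,0)=0$, because every round product cylinder has $A_t=0$ and $F_t=-1$. Therefore
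\begin{equation}\label{Nbounds}
\begin{aligned}
\|\cN[h]\|_Y&\leq C\big(\ve_1\|w\|_X+\|Dh\|_X+\|D^2h\|_X\big),\\
\|\cN[h]^\perp\|_Y&\leq C\big(\ve_1\|w\|_X+\|Dw\|_X+\|D^2w\|_X\big).
\end{aligned}
\end{equation}
We fix $\ve_1$ so small that the terms $C\ve_1$ can be absorbed in the linear estimates for $\cA$ used below. The constants in those estimates depend only on $n$.

\subsection{Complex domains}
Let $B(c,r)$ denote a disc in $\mathbb C$, and define
\[
\Omega:=\bigcup_{-1<x<1}B\big(x,\tfrac14(1-|x|)\big),\qquad\Omega(c,\ell):=c+\ell\,\Omega\quad(c\in\R).
\]
We call these convex sets \emph{spindles}. One has $B(c,\ell/4)\subset\Omega(c,\ell)\subset B(c,\ell)$. The distance from $\Omega(c,\ell-d)$ to the complement of $\Omega(c,\ell)$ is at least $d/4$.

There are universal constants $c,p>0$ with the following property. If $f$ is holomorphic on $\Omega$ with $|f|\leq1$, and $|f|\leq e^{-K}$ on $B(0,\rho)$ with $\rho\leq1/8$, then
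\begin{equation}\label{twoconst}
|f|\leq\exp\big(-c\,\delta^pK/|\log\rho|\big)\quad\text{on }(1-\delta)\Omega.
\end{equation}
Indeed, the three circles theorem gives $|f|\leq\exp(-cK/|\log\rho|)$ on $B(0,1/8)$. The harmonic measure of that disc in $\Omega$ is at least $c\delta^p$ on $(1-\delta)\Omega$, by a Harnack chain of length $O(|\log\delta|)$.

\section{Outline of the proof}\label{outline}

The number $T'+\theta$ is the time at which a cross-section would vanish if it shrank like a cylinder. In Section~\ref{charts} we show that, as long as $|u|\leq\ve$ on a long spindle, $\theta$ is holomorphic there and is almost independent of time.

Along a cylindrical worldline, we let $\ell_j$ be the size of the largest spindle on which this bound can be maintained at time $\tau=j$. Section~\ref{analysis} proves that there are three possibilities. Either the neckpinch is nondegenerate, or $\theta$ is asymptotic to $bx^k$ with $k\geq3$, or $\ell_j$ does not tend to zero. The delicate point is that $\ell_j$ cannot tend to zero slowly. To see this, we construct a very accurate approximate solution whose cross-sections all shrink together, and we compare it with the true solution by means of \eqref{twoconst}.

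Section~\ref{interface} shows that the slope of $\theta$ is conserved along nearby worldlines for as long as they remain in necks. A Bryant soliton with tip curvature $Q$ has slope $Q^{-1/2}$ at infinity, and this gives the rate. The fact that the slope cannot vanish gives the Finiteness Theorem.

\section{Constructing holomorphic charts}\label{charts}

\subsection{A single time step}
Let $\ve>0$. We say that a chart is \emph{controlled on $\Omega(c,\ell)$} at time $\tau$ if the following hold.
\begin{itemize}
\item It is defined for $|x-c|<\ell$, and $\|h\|_{C^7}\leq1$ there with respect to $d\sigma^2+\gamma$.
\item The map $x\mapsto h(x,\tau)\in C^{2+\alpha}(\cS^n)$ extends holomorphically to $\Omega(c,\ell)$, with $|a|,|u|,\|w\|\leq\ve$.
\end{itemize}
We then set
\[
L:=\beta e^{\tau/2}\ell,\qquad W:=\sup_{\Omega(c,\ell)}\|w\|,\qquad\eta:=W+L^{-1/2}.
\]
In the closed setting we always assume $T'\leq T$.

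\begin{lemma}\label{step}
There exist $\ve$, $L_0$, and $\tau_*$ with the following property. Suppose a chart is controlled on $\Omega(c,\ell)$ at a time $\tau_0\geq\tau_*$, with $L\geq L_0$. Then it can be continued for $\tau_0\leq\tau\leq\tau_0+1$ over the real points of
\[
\Omega':=\Omega\big(c,(1-\tfrac12L^{-1/2})\ell\big).
\]
During this step, worldlines move by at most $\ell/L$ in $x$, and at its end $\|h\|_{C^7}\leq\frac12$. Moreover, $h$ extends holomorphically to $\Omega'$, where
\begin{gather}
\|h\|_X\leq\tfrac12\ve_1,\qquad\|Dh\|_X+\|D^2h\|_X\leq CL^{-1/2},\qquad\|w\|_X\leq C(W+L^{-10}),\label{s1}\\
|a(\tau)-a(\tau_0)|+|u(\tau)-e^{\tau-\tau_0}u(\tau_0)|\leq C\eta,\label{s2}\\
\|w(\tau_0+1)\|\leq e^{-\nu}W+L^{-10}.\label{s3}
\end{gather}
\end{lemma}

\begin{proof}
After scaling, we may take $\tau_0=0$, $\beta=1$, $c=0$, and $\ell=L$. Put $\bar g(t)=dx^2+(T'-t)\gamma$, and let $\ve_2\ll\ve_1$.

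\subsubsection*{The real chart}
Transport the given chart along worldlines, and let $\tilde g(t)$ be the pulled-back Ricci flow. We claim that if $\ve$ is small and $K$ and $\tau_*$ are large, then on $|x|\leq L-K$ the flow $\tilde g$ exists throughout the step and is $\ve_2$-close to $\bar g$ in $C^6$. If not, center a sequence of counterexamples at bad points. Their initial metrics are bounded in $C^7$, so they converge to the cylinder in $C^6_{\rm loc}$. The base points therefore form a neck sequence. By Section~\ref{models}, the flows converge to a cylindrical model throughout the step, and the charts converge in $C^7_{\rm loc}$ to a local isometry. This is a contradiction.

Extend $\tilde g$ to $\cS^n\times\R$ by cutting off $\tilde g-\bar g$, and consider
\[
\pl_t\Psi=d\Psi\big(V[\Psi^*\tilde g]\big),\qquad\Psi|_{\tau=0}={\rm id}.
\]
For $\tilde g=\bar g$, the identity is a solution. Writing $\Psi=\exp\xi$, the linearization is $\pl_t\xi=\Delta\xi$ plus terms of order at most one, which are bounded on H\"older spaces. The implicit function theorem in $C^{3+\alpha,(3+\alpha)/2}$ gives a solution with $\xi=O(\ve_2)$. Composing with $\Psi$, we obtain a chart in which \eqref{gauged} holds on $|x|\leq L-K-3$, with $h=O(\ve_2)$ in $C^{2+\alpha,1+\alpha/2}$. Worldlines move by $O(\ve_2)$, and interior estimates give the $C^7$ bound at the end of the step.

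\subsubsection*{The extension}
Let $K'=K+10$. By mollification, choose a smooth function $\chi$ with $|\chi'|\leq1$, with higher derivatives bounded independently of $L$, and with
\[
(L-K'-|x|)_+\leq\chi(x)\leq(L-K'+2-|x|)_+.
\]
Multiply $h$ by a cutoff that equals $1$ near the support of $\chi$. The result solves \eqref{heq} on $\cS^n\times\R$ with a forcing term of size $O(\ve_2)$ that vanishes on the support of $\chi$. For real $|\lambda|<\frac14$, the function
\[
h_\lambda(x,\tau):=h(x+\lambda\chi(x),\tau)
\]
solves the same forced equation with $\pl_x$ replaced by $(1+\lambda\chi')^{-1}\pl_x$.

This problem also makes sense for complex $|\lambda|<\frac14$. Its initial data are defined by hypothesis, and they are $O(\ve+\ve_2)$ in $C^{2+\alpha}(\cS^n\times\R)$ by Cauchy's estimates. Its linearization has the scalar principal part $\Delta_\gamma+e^{-\tau}(1+\lambda\chi')^{-2}\pl_x^2$, which is uniformly parabolic because $|\lambda\chi'|\leq\frac14$. The Schauder estimates for parabolic systems \cite{Sol65} and the contraction principle give a unique small solution. It is $O(\ve+\ve_2)$, uniformly in $L$, and it is holomorphic in $\lambda$. By uniqueness it equals $h_\lambda$ for real $\lambda$.

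Restricting to one value of $x$, we get an $X$-valued holomorphic extension of $h$ to $B(x,\chi(x)/4)$. These extensions agree on the real axis, so they fit together on $\Omega(0,L-K')$. There $\|h\|_X\leq\ve_1/2$, and \eqref{heq} holds by the identity theorem.

\subsubsection*{The modes}
Shrink the spindle by $\sqrt L/10$. Cauchy's estimates then give the second bound in \eqref{s1}. At each point of the spindle, \eqref{heq} is a parabolic equation on $\cS^n$. Schauder estimates and \eqref{Nbounds} give
\[
\|w\|_X\leq CW+C\big(\|Dw\|_X+\|D^2w\|_X\big).
\]
If we shrink by a further $\sqrt L/200$, the last term is at most $CL^{-1/2}$ times the supremum of $\|w\|_X$ over the previous spindle. After forty repetitions, $\|w\|_X\leq C(W+L^{-20})$. One more shrinking and Duhamel's formula give
\[
\|w(1)\|\leq\big(e^{-2\nu}+C\ve_1+CL^{-1/2}\big)W+CL^{-20},
\]
which implies \eqref{s3}. Finally, \eqref{Nbounds} gives $\pl_\tau a=O(\eta)$ and $\pl_\tau u=u+O(\eta)$, which is \eqref{s2}.
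\end{proof}

We fix $\ve$ as in the lemma, and small enough that the bound $\|h\|_{C^7}\leq\frac12$ implies $\|h\|_{C^7}\leq1$ after $\beta$ and $T'-t$ are changed by factors $1+O(\ve)$.

Curvature is a holomorphic function of $(h,Dh,D^2h)$, and $\Theta=F$ on product cylinders. So in each step $\Theta$ extends holomorphically to $\Omega'$, with
\begin{equation}\label{ThetaF}
\Theta=F+O(\eta e^{-\tau}).
\end{equation}
Likewise, at real points $\pl_x$ makes an angle $O(\eta)$ with the least eigendirection of $\Ric$. If a point in the chart is $\delta$-necklike for $T'$, then \eqref{ThetaF} shows that, for each fixed $\Lambda$,
\begin{equation}\label{real}
|u|\leq C\eta+o(1)\qquad(\delta\to0)
\end{equation}
at the real points of $\Omega'$ within $\sigma$-distance $\Lambda$ of it.

\begin{lemma}\label{start}
For all $L$ and $\eta_0>0$ there is $\delta>0$ with the following property. If a worldline is $\delta$-necklike for $T'$ at time $\tau_0-1$, then at time $\tau_0$ there is a chart controlled on a spindle centered at that worldline, with the given value of $L$ and with $|a|,\|w\|\leq\eta_0$.
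\end{lemma}

\begin{proof}
Start at $\tau_0-1$ from a chart of length much greater than $L$ in which $h$ is small in $C^7$. Repeat the first two parts of the previous proof, with $(\tau-\tau_0+1)\chi(x)$ in place of $\chi(x)$. Now only real initial data are needed. The equation acquires a first-order term whose coefficient is bounded in terms of $L$. So the extension at time $\tau_0$ has size at most $C(L)\ve_2$, and we may let $\ve_2\to0$ as $\delta\to0$.
\end{proof}

\subsection{Following a worldline}
We now iterate Lemma~\ref{step} at the times $\tau_j=\tau_0+j$. Let $x_j$ be the coordinate at time $\tau_j$ of a chosen worldline. In step $j$ we use
\[
\beta_j^2:=A(x_j,\tau_j),\qquad\Omega_j:=\Omega(x_j,\ell_j),
\]
where the radii may be chosen freely subject to
\[
\ell_{j+1}\leq\ell_j^-:=(1-L_j^{-1/2})\,\ell_j.
\]
A subscript $j$ denotes evaluation at time $\tau_j$. The conclusions of step $j$ hold on $\Omega(x_{j+1},\ell_j^-)\subset\Omega'$. Note that $u$ and $\theta$ do not depend on $\beta$.

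\begin{lemma}\label{iterate}
Let $L_*$ be sufficiently large. Suppose the chart is controlled on $\Omega_0$, with $|a|,\|w\|\leq L_*^{-1/2}$. As long as $L_j\geq L_*$ and $|u_j|\leq\ve$ on $\Omega_j$, the chart is controlled on $\Omega_j$, one has $\eta_j\leq CL_*^{-1/2}$, and
\begin{gather}
|\theta_{j+1}-\theta_j|\leq C\eta_je^{-\tau_j}\quad\text{on }\Omega(x_{j+1},\ell_j^-),\label{i1}\\
|\log(\beta_{j+1}/\beta_j)|\leq C\eta_j,\qquad W_{j+1}\leq e^{-\nu/2}W_j+2L_j^{-10},\label{i2}\\
\sup_{\Omega_j}|a_j|\leq C\frac{\ell_j}{\ell_0}\sup_{\Omega_0}|a_0|+C\sum_{i<j}\frac{\ell_j}{\ell_i}\,\eta_i.\label{i3}
\end{gather}
Also, $|x_j-x_i|\leq C\ell_i/L_i$ for $i<j$.
\end{lemma}

\begin{proof}
We argue by induction. Estimates \eqref{i1} and \eqref{i2} follow from Lemma~\ref{step}, since changing $\beta$ alters $\|w\|$ by a factor $1+O(\eta_j)$. They imply the bound on $\eta_j$. The numbers $\ell_j/L_j=\beta_j^{-1}e^{-\tau_j/2}$ decrease geometrically, which gives the bound on $x_j-x_i$.

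The function $\log A(\cdot,\tau_{i+1})-\log A(\cdot,\tau_i)$ is holomorphic and $O(\eta_i)$ on $\Omega(x_{i+1},\ell_i^-)$. Its oscillation over $\Omega_j$ is at most $C\eta_i\ell_j/\ell_i$. This follows from Cauchy's estimate if $\ell_j\leq\ell_i/100$, and it is trivial otherwise. Since $a_j(x_j)=0$, summing over $i$ gives \eqref{i3}.

It remains to see that $|a_j|\leq\ve$. Group the indices $i<j$ by the dyadic size of $\ell_i/\ell_j$. Within a group, $L_{i'}\geq\frac12e^{(i'-i)/3}L_i$ for $i<i'$. By \eqref{i2}, the sum of $\eta_i$ over a group is at most $CL_*^{-1/2}$. Hence \eqref{i3} gives $|a_j|\leq CL_*^{-1/2}\leq\ve$.
\end{proof}

\section{Analysis of a cylindrical worldline}\label{analysis}

Let $q$ be a cylindrical worldline with singular time $T$. We take $T'=T$, start at a large integer time $j_0$ by Lemma~\ref{start}, and index the steps so that $\tau_j=j$. We choose $\ell_{j+1}$ to be \emph{the largest number not exceeding $\ell_j^-$ for which $|u_{j+1}|\leq\ve$ on $\Omega_{j+1}$}. An index $j$ is \emph{active} if $\ell_j<\ell_{j-1}^-$. In that case $\sup_{\Omega_j}|u_j|=\ve$.

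\begin{lemma}\label{Lgrows}
If $L_*$ and then $j_0$ are chosen large, the construction continues for all $j\geq j_0$. Moreover, $L_j\to\infty$ and $\eta_j\to0$.
\end{lemma}

\begin{proof}
By normal families, there is a universal $c>0$ such that a holomorphic function on $\frac65\Omega$ that is bounded by $3$, and is bounded by $c$ on $[-1,1]$, is bounded by $1$ on $\Omega$. In the variable $\sigma$ at time $j+1$, the function $u_{j+1}$ is bounded by $3\ve$ on a spindle of size $\frac32L_j$. Fix $\Lambda$. If $L_*$ is large and $j\geq j(\Lambda)$, then \eqref{real} bounds it by $c\ve$ at the real points of that spindle with $|\sigma|\leq\Lambda$. Hence
\[
L_{j+1}\geq\min\{\tfrac54L_j,\Lambda\}.
\]
Taking $j_0\geq j(L_*)$ keeps $L_j\geq L_*$. Since $\Lambda$ is arbitrary, $L_j\to\infty$, and then $\eta_j\to0$ by \eqref{i2}.
\end{proof}

We translate $x$ so that $x_j\to0$. Then $|x_j|\leq C\ell_j/L_j$, so for large $j$
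\[
B(0,\ell_j/5)\subset\Omega_j\subset B(0,\tfrac32\ell_j).
\]
Put $f_j(\zeta):=u_j(\ell_j\zeta)$ on $\Omega_j/\ell_j$. The rest of this section proves that one of the following alternatives holds.
\begin{itemize}
\item[(I)] $\inf\ell_j>0$.
\item[(II)] $f_j=\ve\zeta^2+o(1)$ and $\ell_{j+1}/\ell_j\to e^{-1/2}$.
\item[(III)] After a dilation of $x$, we have $\beta_j\to1$, and there are an integer $k\geq3$ and a real $b\neq0$ with
\[
\theta_j(z)=bz^k+o(e^{-j})\ \text{ on }\Omega_j,\qquad|b|\,\ell_j^k\sim\ve e^{-j}.
\]
\end{itemize}
In cases (II) and (III), $\ell_j$ decreases geometrically, so $\sup_{\Omega_j}|a_j|\to0$ by \eqref{i3}.

\subsection{The low modes}

\begin{lemma}\label{low}
Either $L_j$ grows at least exponentially, or $f_j=\pm\ve\zeta^2+o(1)$ with a fixed sign and $\ell_{j+1}/\ell_j\to e^{-1/2}$.
\end{lemma}

\begin{proof}
Write $f_j=\sum c_{m,j}\zeta^m$. Then $|c_{m,j}|\leq5^m\ve$, and $c_{0,j}\to0$ by \eqref{real}. Fix an integer $s$ and put $\rho=\ell_{j+s}/\ell_j$. By \eqref{i1}, as $j\to\infty$,
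\begin{equation}\label{window}
f_{j+s}(\zeta)=e^sf_j(\rho\zeta)+o(1),\qquad L_{j+s}/L_j=(1+o(1))\,e^{s/2}\rho.
\end{equation}
If $\rho\leq1/20$, some index in $(j,j+s]$ is active. The last such index has radius $(1+o(1))\ell_{j+s}$, so
\begin{equation}\label{active}
\ve\leq\max_{|\zeta|\leq2}|e^sf_j(\rho\zeta)|+o(1).
\end{equation}

Let $N\in\{1,2\}$ and $E_j=\max_{1\leq m\leq N}|c_{m,j}|$. Suppose that $E_j\geq\delta$. Then \eqref{window} and the bound on $c_{m,j+s}$ give $e^s\rho^N\leq C/\delta$. So for large $s$, the terms of degree greater than $N$ in $e^sf_j(\rho\zeta)$ sum to at most
\[
Ce^s\rho^{N+1}\leq C_\delta\,e^{-s/N}\qquad(|\zeta|\leq2).
\]
By \eqref{active}, it follows that $E_{j+s}\geq\ve/12$ for each fixed $s\geq s(\delta)$, provided $j$ is large.

Apply this repeatedly with $\delta=\ve/12$ and $s(\delta)\leq s\leq2s(\delta)$. We conclude that if $E_j\not\to0$, then $E_j\geq\ve/12$ for all large $j$. Letting $s\to\infty$, we see that in this case the terms of degree greater than $N$ in $f_j$ tend to zero uniformly.

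For $N=1$, this case would give $\rho\leq Ce^{-s}$ for all large $j$, contradicting $L_j\to\infty$. Hence $c_{1,j}\to0$.

For $N=2$, it gives $f_j=c_{2,j}\zeta^2+o(1)$ with $|c_{2,j}|\geq\ve/12$. An inactive index multiplies $c_{2,j}$ by $e+o(1)$, while $|c_{2,j}|=\ve+o(1)$ at an active index. So all large indices are active, and \eqref{window} with $s=1$ gives the second alternative.

If instead $c_{2,j}\to0$, then \eqref{active} gives $\rho\geq ce^{-s/3}$. For a large fixed $s$, we get $L_{j+s}\geq2L_j$ for all large $j$.
\end{proof}

\begin{lemma}\label{sign}
In the second alternative of Lemma~\ref{low}, the sign is positive. Thus {\rm(II)} holds.
\end{lemma}

\begin{proof}
Suppose the sign is negative. Since $L_{j+1}/L_j\to1$, estimate \eqref{i2} gives $W_j\leq CL_j^{-10}$. By \eqref{lip} and \eqref{s1}, the invariant metric $A\,dx^2+F\gamma$ solves \eqref{gauged} up to an error that is holomorphic and $O(L_j^{-10})$ in rescaled units. The $D$-derivatives of the error at $x=0$ obey the same bound.

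Let $\pl_s=A^{-1/2}\pl_x$ and $J=F_{ss}$. Under Ricci flow of $ds^2+F\gamma$,
\[
F_t=F_{ss}+\frac{n-2}2\,\frac{F_s^2}F-1,\qquad[\pl_t,\pl_s]=-n\Big(\frac{F_{ss}}{2F}-\frac{F_s^2}{4F^2}\Big)\pl_s.
\]
Hence
\[
J_t=F_{ssss}-\frac{2J^2}F+O\Big(\frac{|F_sF_{sss}|}F+\frac{F_s^2|J|}{F^2}+\frac{F_s^4}{F^3}\Big).
\]
In our gauge, the term $V(J)$ and the error above must be added.

For $j\leq\tau\leq j+1$ and $|z|\leq\ell_j/6$, we have $u=-\ve e^{\tau-j}(z/\ell_j)^2+o(1)$ and $a=o(1)$. Let $\pl=(1+a)^{-1/2}D$ be the rescaled arclength derivative. Cauchy's estimates at $x=0$ give
\[
J=\pl^2u=-(2\ve+o(1))L_j^{-2},\qquad\pl^mu=o(L_j^{-m})\quad(m=0,1,3,4).
\]
In rescaled units, $V=O(L_j^{-1})$ there. Therefore $\pl_\tau J=-2J^2+o(L_j^{-4})<0$ at $x=0$ for large $\tau$. A negative decreasing function cannot tend to zero, which contradicts $L_j\to\infty$.
\end{proof}

\subsection{Necks of finite order}
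For the rest of this section, suppose that $L_j$ grows at least exponentially. By \eqref{i2}, $\eta_j$ decays exponentially and $\beta_j$ has a positive limit. We dilate $x$ to make this limit $1$. For some $0<\kappa\leq\frac14$ and all large $j$,
\begin{equation}\label{expo}
\eta_j\leq e^{-\kappa j},\qquad|\theta_{j+1}-\theta_j|\leq e^{-(1+\kappa)j}\ \text{ on }\Omega(x_{j+1},\ell_j^-).
\end{equation}
Define
\[
\phi_j:=-\log\ell_j,\qquad\mu:=\limsup\phi_j/j\in[0,\tfrac12).
\]
The increments of $\phi_j$ at inactive indices are summable.

\begin{lemma}\label{finite}
If $\mu>0$, then {\rm(III)} holds.
\end{lemma}

\begin{proof}
Write $\theta_j=\sum b_{m,j}z^m$, so that $|b_{m,j}|\leq\ve e^{-j}(5/\ell_j)^m$. If $m\mu\leq1$, then \eqref{expo} shows that $b_{m,j}$ has a real limit $b_m$, with
\[
|b_{m,j}-b_m|\leq e^{-(1+\kappa-m\mu)j+o(j)}.
\]
If $m\mu<1$, the bound on $b_{m,j}$ forces $b_m=0$.

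Consider any sequence of indices along which $\phi_j/j\to\mu$, and put $j'=\lceil j/(1+\kappa/2)\rceil$. Then $\theta_j-\theta_{j'}=o(e^{-j})$ on $\Omega_j$. We estimate $\theta_{j'}$ on $|z|\leq2\ell_j$. Replacing $b_{m,j'}$ by $b_m$ for $m\mu\leq1$ causes an error of at most $e^{-(1+\kappa)j'+o(j)}=o(e^{-j})$. Let $m_0$ be the least integer with $m_0\mu>1$. Since $\phi_j-\phi_{j'}\geq\mu(j-j')-o(j)$, the remaining terms sum to at most
\[
Ce^{-j'}(10\,\ell_j/\ell_{j'})^{m_0}\leq e^{-j'-m_0\mu(j-j')+o(j)}=o(e^{-j}).
\]
So along this sequence $\theta_j=o(e^{-j})$ on $\Omega_j$, unless $k=1/\mu$ is an integer, in which case $\theta_j=b_kz^k+o(e^{-j})$.

We may choose the sequence to consist of active indices, because passing back to the last active index changes $\phi_j$ by a bounded amount. At those indices $\sup|\theta_j|=\ve e^{-j}$. Hence $k$ is an integer and $b:=b_k\neq0$. Since $\mu<\frac12$, we have $k\geq3$.

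The bound on $b_{k,j}$ now gives $\phi_j\geq j/k-C$. Thus $\phi_j/j\to\mu$ along the full sequence, and the expansion holds for all large $j$. As in Lemma~\ref{low}, all large indices are then active, which gives $|b|\ell_j^k\sim\ve e^{-j}$.
\end{proof}

\subsection{Necks of infinite order}

\begin{lemma}\label{log}
If $\mu=0$, then $\phi_j=O(\log j)$.
\end{lemma}

\begin{proof}
Choose $\vartheta>1$ with $\vartheta^2<1+\kappa$. Put $j_i=\lfloor\vartheta^i\rfloor$ and $\Delta_i=\phi_{j_{i+1}}-\phi_{j_i}$. By \eqref{expo}, $\theta_j-\theta_{j_i}=o(e^{-j_{i+2}})$ on $\Omega_j$ for $j_i\leq j\leq j_{i+2}$. The function
\[
\Phi(s):=\log\max_{|z|=e^{-s}}|\theta_{j_i}(z)/\ve|,\qquad s\geq\phi_{j_i}+2,
\]
is convex by the three circles theorem.

Suppose that $i$ is large and $\Delta_i\geq4$. Then $(j_i,j_{i+1}]$ contains an active index, and the last one has radius $(1+o(1))\ell_{j_{i+1}}$. Therefore
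\[
\Phi(\phi_{j_i}+2)\leq-j_i,\qquad\Phi(\phi_{j_{i+1}}-1)\geq-j_{i+1}-1,\qquad\Phi(\phi_{j_{i+2}}+2)\leq-j_{i+2}+1.
\]
Convexity gives
\[
\Delta_{i+1}+3\geq\frac{j_{i+2}-j_{i+1}-2}{j_{i+1}-j_i+1}\,(\Delta_i-3)\geq(\vartheta-C\vartheta^{-i})(\Delta_i-3).
\]
The numbers $d_i=\vartheta^{-i}\Delta_i$ tend to zero because $\mu=0$. So the last inequality implies $d_i\leq d_{i+1}+C\vartheta^{-i}$, and this also holds when $\Delta_i<4$. Summing, we get $d_i\leq C\vartheta^{-i}$. Thus $\Delta_i$ is bounded.
\end{proof}

\begin{lemma}\label{infinite}
If $\mu=0$, then {\rm(I)} holds.
\end{lemma}

\begin{proof}
We use $\beta=1$ throughout. By \eqref{s1}, $\|h\|_X\leq\ve_1$ in every late step. Fix a large integer $m$, and put
\[
N=m^3,\qquad r=e^{-m/4},\qquad\delta=m^{-1/(2p)},
\]
with $p$ as in \eqref{twoconst}. By Lemma~\ref{log}, $\ell_N\geq m^{-C}$. So $r$ times any power of $m$ is negligible compared with $\delta\ell_N$. We will show that
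\begin{equation}\label{goal}
\ell_{2m}\geq(1-4\delta)\,\ell_m.
\end{equation}
Multiplying these inequalities over $m,2m,4m,\dots$ then proves the lemma.

For $U\subset\mathbb C$, let $U^{(i)}$ be the set of points at distance greater than $ir$ from the complement of $U$. For a function $v(z,\tau)$ that is holomorphic in $z\in U$, let $\|v\|_j$ be the supremum over $U$ of its $X$-norm on $[j,j+1]$. Define
\[
|v|_{\lambda,U}:=\max_je^{-\lambda(j-m)}\|v\|_j,
\]
where $j$ runs over the steps under consideration, starting from $j=m$. Cauchy's estimates bound $Dv$ and $D^2v$ on $U^{(1)}$ by $Cr\|v\|_j$.

\subsubsection*{An approximate solution}
Let $U\subset\Omega_m$, and let $v$ be defined on $U\times[m,N]$ with $\|v\|_j\leq\ve_1$. Following the Lyapunov--Perron method, we define $\cP v$ on $U^{(1)}$ to be the solution of
\[
\pl_\tau(\cP v)=\cA(\cP v)+\cN[v]
\]
whose $a$- and $w$-components agree with those of $h$ at $\tau=m$, and whose $u$-component vanishes at $\tau=N$.

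If $\|v^\perp\|_j\leq e^{-\kappa m/2}$ for all $j$, then \eqref{Nbounds} bounds $\cN[v]$ by $C(\ve_1e^{-\kappa m/2}+r)$ in each step. The $w$-component of $\cP v$ is then at most $e^{-\kappa m/2}$, its $u$-component is $O(e^{-\kappa m/2})$, and its $a$-component changes by $O(Ne^{-\kappa m/2})$. So $\cP v$ obeys the same two bounds as $v$. We may therefore define $v_0=0$ and $v_{i+1}=\cP v_i$, with $v_i$ holomorphic on $\Omega_m^{(i)}$.

The number $\frac12$ separates the eigenvalue $1$ from the rest of the spectrum of $\cA$. Hence the linear solution operator is bounded in the weight $\lambda=\frac12$, uniformly in $N$. By \eqref{lip},
\begin{equation}\label{contract}
|\cP v-\cP v'|_{1/2,U^{(1)}}\leq e^{-1}|v-v'|_{1/2,U}
\end{equation}
whenever $\|v\|_j,\|v'\|_j\leq\ve_1$. Put $\hat h=v_N$. On $\Omega_m^{(N)}$, its $u$-component satisfies $\hat u=O(e^{-\kappa m/2})$, and $|v_N-v_{N-1}|_{1/2}\leq e^{-N}$.

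\subsubsection*{Comparison at time $m$}
By construction, $(h-\hat h)(z,m)=f(z)\,\be_2$, where $f$ is holomorphic and $|f|\leq1$ on $\Omega(0,(1-\delta)\ell_m)$. On the small disc $B=B(0,\ell_N/5)$, the true solution exists up to time $N$ and satisfies
\[
h=\cP h+e^{\tau-N}u(\cdot,N)\,\be_2.
\]
So \eqref{contract} gives
\[
|h-v_{i+1}|_{1/2,B^{(i+1)}}\leq e^{-1}|h-v_i|_{1/2,B^{(i)}}+Ce^{-(N-m)/2}.
\]
After $N$ iterations, we obtain $|f|\leq e^{-N/3}$ on $B(0,\ell_N/10)$. Now \eqref{twoconst} gives
\begin{equation}\label{tiny}
|f|\leq\exp\big(-c\,m^{5/2}/\log m\big)\leq e^{-m^2}\quad\text{on }\Omega(0,(1-2\delta)\ell_m).
\end{equation}

\subsubsection*{Comparison up to time $2m$}
Put $\hat\ell_j=(1-3\delta)\ell_m-20(j-m)Nr$. We show by induction that $\ell_j\geq\hat\ell_j$ for $m\leq j\leq2m$, which implies \eqref{goal}. This is clear for $j=m$; suppose it holds for some $j<2m$. Since $\ell_j-\ell_j^-$ and $x_{j+1}$ are $O(r)$, the true solution exists for $m\leq\tau\leq j+1$ on $U=\Omega(0,\hat\ell_j-Nr)$. The difference $d=h-\hat h$ solves
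\[
\pl_\tau d=\cA d+\cN[h]-\cN[v_{N-1}],\qquad d(\cdot,m)=f\be_2.
\]
The weight $\lambda=2$ exceeds the whole spectrum of $\cA$. So \eqref{lip} and \eqref{tiny} give, on this time interval,
\[
|d|_{2,U^{(i+1)}}\leq Ce^{-m^2}+e^{-1}\big(|d|_{2,U^{(i)}}+e^{-N}\big).
\]
After $N$ iterations, $|d|_{2,U^{(N)}}\leq Ce^{-m^2}$. Hence
\[
|u_{j+1}|\leq Ce^{-\kappa m/2}+Ce^{2m-m^2}<\ve\quad\text{on }U^{(N)}\supset\Omega(x_{j+1},\hat\ell_{j+1}).
\]
Since $\hat\ell_{j+1}\leq\ell_j^-$, the maximality of $\ell_{j+1}$ gives $\ell_{j+1}\geq\hat\ell_{j+1}$.
\end{proof}

\section{The neck--tip interface}\label{interface}

We keep the notation of Section~\ref{analysis}, and write $t(j)=T-e^{-j}$. For a large index $j_1$, let $U_q$ be the image at time $t(j_1)$ of the part $|x|<\ell_{j_1}/20$ of the chart. It is a neighborhood of $q$ in that time slice.

\begin{lemma}\label{slope}
If $j_1$ is large, the following holds. Let $(q_i,t_i)$ be a neck sequence with $t_i\to T$ whose worldlines pass through $U_q$. In the closed setting, assume $T_i\leq T$. Then, along a subsequence, one of two alternatives holds.
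\begin{itemize}
\item[(a)] We have $t_i<T$ and $(T-t_i)R(q_i,t_i)\leq C$, and $q_i$ and $q$ lie in the same component of the time slice at $t_i$.
\item[(b)] There are unit vectors at $(q_i,t_i)$, whose angles with the least eigendirection of $\Ric$ tend to zero, in which the derivatives $P_i$ of $\Theta$ satisfy
\[
|P_i|\geq|T-T_i|>0.
\]
If moreover $T_i<T$, then {\rm(III)} holds at $q$, and
\[
|P_i|\sim k\,|b|^{1/k}(T-T_i)^{1-1/k}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $y_j$ be the coordinate of $q_i$ at time $t(j)$. If $|y_j|<\ell_j/10$ for all $j\geq j_1$ with $t(j)\leq t_i$, then (a) holds by \eqref{ThetaF}. Here $t_i<T$, since otherwise $R$ would blow up along $q_i$ at time $T\leq t_i$. In case (I) this always happens if $j_1$ is large, because worldlines then move by much less than $\inf\ell_j$.

\subsubsection*{Leaving the spindle}
So we may assume that (II) or (III) holds. Then $f_j=\pm\ve\zeta^k+o(1)$ for some $k\geq2$. Let $m=m(i)$ be the first index with $|y_m|\geq\ell_m/10$; we may assume $t(m)\leq t_i$. Since $\ell_{j+1}/\ell_j\to e^{-1/k}$, we have $|y_m|\leq\ell_m/5$. Also $|u_m(y_m)|\geq\frac12\,10^{-k}\ve$.

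By Lemma~\ref{backward}, $q_i$ is $\delta$-necklike for $T_i$ on $[t(m),t_i]$, where $\delta$ is small if $j_1$ and $i$ are large. Comparing with \eqref{ThetaF}, we get
\begin{equation}\label{Ti}
e^m(T_i-T)=u_m(y_m)+O(\delta+\eta_m).
\end{equation}
For large $j_1$, this shows that $|T_i-T|$ is comparable to $e^{-m}$. Hence $m\to\infty$, and we may let $\delta\to0$ as $i\to\infty$. In case (II), \eqref{Ti} gives $T_i>T$. In case (III), it gives $T_i-T\sim by_m^k$.

Put $P=\theta_m'(y_m)$. By Cauchy's estimate, $|P|$ is comparable to $e^{-m}/\ell_m$, and in case (III) we have $|P|\sim k|b||y_m|^{k-1}$. Also $\beta_m\ell_m=e^{-m/2}L_m\to0$ in both cases. So (b) follows once we show that $P_i\sim P/\beta_m$.

\subsubsection*{Conservation of the slope}
We restart the iteration at time $t(m)$, now following $q_i$ and using $T'=T_i$. Quantities in this iteration carry tildes. Thus $\tilde\theta_0=\theta_m+T-T_i$, and $\tilde u_0(y_m)\to0$ by \eqref{Ti}. We prescribe the radii
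\[
\tilde\ell_j=c_0\ell_me^{-j}.
\]
Choose $c_0>0$, independent of $i$, so small that
\[
|\tilde\theta_0'-P|\leq\tfrac14|P|\ \text{ on }\tilde\Omega_0,\qquad c_1:=|P|\,\tilde\ell_je^{\tilde\tau_j}\leq\tfrac14\ve.
\]
The number $c_1$ does not depend on $j$, and it is bounded below independently of $i$. As $i\to\infty$, we have $\tilde a_0,\tilde w_0\to0$ and $\tilde L_0\to\infty$, so Lemma~\ref{iterate} applies.

Fix a large $\Lambda\geq2L_*$. We carry out step $j$ as long as $\tilde L_j\geq\Lambda$ and the step begins no later than $t_i$. The numbers $\tilde L_j$ decrease geometrically, so \eqref{i2} gives
\begin{equation}\label{sumeta}
\sum\tilde\eta_j\leq C\Lambda^{-1/2}+o(1).
\end{equation}
By \eqref{s2} and Cauchy's estimate, $\tilde\theta'$ changes during step $j$ by at most $C\tilde\eta_j|P|/c_1$ on $\Omega(\tilde x_j,\tilde\ell_j/2)\supset\tilde\Omega_{j+1}$. By induction, $|\tilde\theta_j'-P|\leq\frac12|P|$ on $\tilde\Omega_j$. Together with \eqref{real} at the center, this gives
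\[
|\tilde u_j|\leq\tfrac32c_1+C\Lambda^{-1/2}+o(1)\leq\ve\quad\text{on }\tilde\Omega_j,
\]
so the induction continues.

Suppose that $\tilde L_j$ drops below $\Lambda$ at or before time $t_i$. Then \eqref{real} gives $|\tilde u_j|\leq C\Lambda^{-1/2}+o(1)$ at all real points of $\tilde\Omega_j$. But the bound on $\tilde\theta_j'$ shows that $\tilde u_j$ varies by at least $c_1$ over those points. This is impossible for large $\Lambda$ and $i$. So $t_i$ lies in one of the steps we carry out.

Over all these steps, $q_i$ moves by $o(\ell_m)$ in $x$. By \eqref{sumeta}, \eqref{i2}, and Cauchy's estimate applied to \eqref{ThetaF}, we find that at $(q_i,t_i)$
\[
\pl_x\Theta=\big(1+O(\Lambda^{-1/2})+o(1)\big)P,\qquad|\pl_x|=\big(1+O(\Lambda^{-1/2})+o(1)\big)\beta_m.
\]
The angle between $\pl_x$ and the least eigendirection of $\Ric$ is $O(\Lambda^{-1/2})+o(1)$. Since $\Lambda$ is arbitrary, the proof is complete.
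\end{proof}

\section{Completing the proofs}\label{proofs}

\subsection{The blow-up rate}

\begin{proof}[Proof of the Main Theorem]
If a compact model occurs, then $g(t)$ has positive curvature operator at some time, and the singularity is Type-I \cite{Ham82,BW08}. So we assume that the singularity is Type-II and that every model is cylindrical or a Bryant soliton.

Cover the compact set $Z$ by finitely many of the neighborhoods $U_q$. Let $\mathcal R$ be the finite set of pairs $(k,k^{-2}|b|^{-2/k})$ that come from those centers $q$ satisfying (III).

\subsubsection*{The curvature of caps}
Call $(p_i,t_i)$ a \emph{cap sequence} if the rescaled flows converge to the Bryant soliton and $Q_i(T-t_i)\to\infty$, where $Q_i$ is the tip scalar curvature of the approximating soliton. We claim that along a subsequence
\begin{equation}\label{caprate}
Q_i\sim C_*(T-t_i)^{-2+2/k}\quad\text{for some }(k,C_*)\in\mathcal R.
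\end{equation}

On a Bryant soliton with potential $f$ and tip curvature $Q$, we have $R+|\nabla f|^2=Q$ and $\pl_t\Theta=\langle\nabla\Theta,\nabla f\rangle$, and both gradients are radial. At infinity, $R\to0$ and $\pl_t\Theta\to-1$. Hence $|\nabla\Theta|\to Q^{-1/2}$ there.

Choose points $q_i$ whose rescaled distance from $p_i$ tends to infinity slowly enough. Then $(q_i,t_i)$ is a neck sequence with $(T-t_i)R(q_i,t_i)\to\infty$, and $Q_i^{1/2}\nabla\Theta$ is asymptotic to a unit vector in the least eigendirection of $\Ric$. In particular, $T-T_i\sim T-t_i$. By Lemma~\ref{backward}, a subsequence of the $q_i$ lies in one of the chosen neighborhoods. Alternative (a) of Lemma~\ref{slope} is excluded. So (b) gives
\[
Q_i^{-1/2}\sim k|b|^{1/k}(T-t_i)^{1-1/k},
\]
which is \eqref{caprate}.

\subsubsection*{High curvature leads to caps}
Suppose that $(T-t_i)R(p_i,t_i)\to\infty$. If the limit model is the Bryant soliton, this is a cap sequence.

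If the model is cylindrical, fix a small $\delta>0$ and follow $p_i$ until the first time $t_i'$ at which $|\omega|=\delta$. Until then $\pl_t\Theta\leq-\frac12$. So $t_i'$ exists, and $t_i'-t_i\leq2\Theta(p_i,t_i)=o(T-t_i)$. Convergence to the cylinder shows that $R(p_i,t_i')/R(p_i,t_i)\to\infty$. Hence, along a subsequence, $(p_i,t_i')$ is a cap sequence with
\begin{equation}\label{later}
T-t_i'\sim T-t_i,\qquad Q_i/R(p_i,t_i)\to\infty.
\end{equation}
Since the singularity is Type-II, it follows that cap sequences exist.

\subsubsection*{Conclusion}
Let $(k,C_*)$ be the lexicographically largest pair in $\mathcal R$ that occurs in \eqref{caprate} for some cap sequence. Put
\[
G(t)=(T-t)^{2-2/k}\max R(\cdot,t).
\]
Then $\limsup G\geq C_*$. Suppose that $G(t_i)\to G_\infty\in(0,\infty]$ with $t_i\to T$, and let $p_i$ be maximum points of $R(\cdot,t_i)$. A cylindrical limit would contradict \eqref{caprate}, \eqref{later}, and the maximality of $k$. So the limit is the Bryant soliton, based at its tip, and \eqref{caprate} gives $(k,G_\infty)\in\mathcal R$ and $G_\infty\leq C_*$.

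Thus $G$ has only finitely many limit values as $t\nearrow T$. Since $G$ is continuous, it converges, and its limit is $C_*$.

The same argument shows that any sequence of points with $|\Rm|$ comparable to $\max R$ has Bryant limits, with $Q_i\leq(1+o(1))\max R$. Hence $\sup|\Rm|\sim c_n\max R$, where $c_n$ is the ratio of these quantities on the Bryant soliton. Finally, at the center $q$ that gives the pair $(k,C_*)$, we have $a_j,w_j\to0$. The stated form of the metric follows from (III), \eqref{s1}, and \eqref{s2}.
\end{proof}

\subsection{The singular times}

\begin{proof}[Proof of the Finiteness Theorem]
Call the singular time of a cylindrical worldline a \emph{neck time}. Call the time at which a compact component shrinks to a round point an \emph{extinction time}.

Let $T$ be a singular time, and choose a corresponding sequence that converges to a model. If the model is noncompact, a diagonal argument gives a neck sequence, and $T$ is a neck time by Lemma~\ref{backward}. If the model is compact, then $T$ is a limit of extinction times. So it suffices to show that neither kind of time can accumulate. In each case we produce a neck sequence, apply Lemma~\ref{backward} to obtain a limiting cylindrical worldline $q$, and contradict Lemma~\ref{slope} at $q$.

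\subsubsection*{Neck times}
Suppose $S_i\to T$ and $S_i\neq T$, where $S_i$ is the singular time of a cylindrical worldline $q_i$. Along $q_i$, we have $\Theta\to0$ and $|\nabla\Theta|\to0$ as $t\nearrow S_i$. Choose $t_i$ so close to $S_i$ that $(q_i,t_i)$ is a neck sequence with
\[
|T-t_i|\,R(q_i,t_i)\to\infty,\qquad|\nabla\Theta(q_i,t_i)|<\tfrac12|T-S_i|<|T-T_i|.
\]
Then both alternatives of Lemma~\ref{slope} fail.

\subsubsection*{Extinction times}
Suppose that components $N_i$ shrink to round points at distinct times $S_i\to T$, with $S_i\neq T$. Fix $0<\delta<\frac13$. On any compact component with $\Ric\geq\delta Rg$, we have
\begin{equation}\label{compare}
\max R\leq C(\delta)\,(1+\min R).
\end{equation}
Otherwise, rescaling at maximum points would give a noncompact model with $\omega\geq\delta$ everywhere, and there is no such model.

Let $(s_i,S_i)$ be the maximal interval on which $N_i$ is an ordinary compact solution with $\Ric>\delta Rg$. On this interval, the maximum principle gives
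\[
\min R\leq\frac3{2(S_i-t)},\qquad\max R\geq\frac1{2(S_i-t)}.
\]
By \eqref{compare} and properness, $N_i$ extends to time $s_i$, and slightly earlier if $s_i>0$.

We claim that $s_i\to T$. If not, then at some fixed time $t_0<T$ infinitely many distinct components $N_i$ would meet the compact set $\{R\leq C\}\cap\cM_{t_0}$, which is impossible. So at time $s_i$ we have $\min R\to\infty$ by \eqref{compare}, and $\min\omega=\delta$ by maximality of the interval.

Letting $\delta\to0$ slowly, we obtain times $t_i\to T$ at which $N_i$ has positive Ricci curvature, $\min R\to\infty$, and $\min\omega\to0$. Let $q_i$ be a minimum point of $R$ on $N_i$ at time $t_i$. A limit model at $(q_i,t_i)$ is not compact, because $\min\omega\to0$. It is not the Bryant soliton, on which $R$ has no minimum. So $(q_i,t_i)$ is a neck sequence.

Alternative (b) of Lemma~\ref{slope} fails because $\nabla R(q_i,t_i)=0$. Alternative (a) would put $q$ in $N_i$, so that $q$ would end at time $S_i\neq T$. This contradiction proves that the singular times do not accumulate.

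Between consecutive singular times, $R$ is locally bounded in time. By properness, $\cM$ is then an ordinary Ricci flow on a closed manifold with finitely many components. The Main Theorem applies to each component that becomes singular.
\end{proof}

\end{document}
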